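\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\def\F{{\mathbb F}} \def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\C{{\mathbb C}}
\def\P{{\mathbb P}} \def\V{{\mathbb V}} \def\L{{\mathbb L}} \def\Qb{{\overline{\mathbb Q}}}
\def\MM{{\mathcal M}} \def\Mb{{\overline{\mathcal M}}} \def\AA{{\mathcal A}}
\def\GG{{\mathcal G}} \def\HH{{\mathcal H}} \def\UU{{\mathcal U}}
\def\Aut{{\rm Aut}} \def\Gal{{\rm Gal}} \def\Sp{{\rm Sp}} \def\Sym{{\rm Sym}}
\def\Fr{{\rm Fr}}
\title{\bf Level $\ell$ mapping class groups are not $\ell$-good}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\Gamma_{g,n}[\ell]$ be the level $\ell$ subgroup of the mapping class group of a genus $g$
surface with $n$ marked points. We prove that, for every $g\ge 2$ and every prime $\ell\ge 7$, this
group is not $\ell$-good: its pro-$\ell$ completion does not compute its mod $\ell$ cohomology. In
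fact, a single cohomology class survives in all the subgroups that are open in the pro-$\ell$
topology. The obstruction is arithmetic. We show that the Galois group of $\Q(\mu_\ell)$ acts on the
cohomology of the completion through a pro-$\ell$ group, and that it does not act in this way on the
cohomology of $\Gamma_{g,n}[\ell]$. Most of the work goes into the second assertion, for which we
prove that every level one cusp form occurs in the cohomology of the moduli space of curves of
every genus $g\ge 2$ with symplectic coefficients.
\end{abstract}


\section{Introduction}

Let $\ell$ be a prime, and write $G^{(\ell)}$ for the pro-$\ell$ completion of a group $G$. One
calls $G$ {\it $\ell$-good}, or {\it cohomologically $\ell$-complete}, if the {\it comparison map}
\[
H^i(G^{(\ell)};\F_\ell)\longrightarrow H^i(G;\F_\ell)
\]
is bijective for all $i$. We call a subgroup of $G$ {\it $\ell$-open} if it is the preimage of an
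open subgroup $U$ of $G^{(\ell)}$. Its own pro-$\ell$ completion is then $U$. Free groups and
surface groups are $\ell$-good. So are pure braid groups, a fact used by Linnell and Schick
\cite{LS} in their work on the Atiyah conjecture.

Let $\Gamma_{g,n}$ be the pure mapping class group of a closed oriented surface $\Sigma_g$ with $n$
marked points, and let $\Gamma_{g,n}[N]$ be the kernel of its action on $H_1(\Sigma_g;\Z/N)$. We
omit $n$ when it is zero. The group $\Gamma_g[\ell]$ embeds in its pro-$\ell$ completion
\cite{Paris}. The group $\Gamma_{g,n}[\ell]^{(\ell)}$ is an open subgroup of the {\it relative
pro-$\ell$ completion} of $\Gamma_{g,n}$, studied by Hain and Matsumoto \cite{HM}.

Is $\Gamma_{g,n}[\ell]$ an $\ell$-good group? This is the pro-$\ell$ form of the problem of the
goodness of mapping class groups. The answer is positive for $g\le 1$. A positive answer in all
genera, stated for the relative completion, was announced in 2002 in the preprint \cite{Rel}. We
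know of no published proof or counterexample. We show that the answer is negative.

{\bf Theorem 1.1.} {\it Let $g\ge 2$, $n\ge 0$, and let $\ell\ge 7$ be a prime. Then
$\Gamma_{g,n}[\ell^k]$ is not $\ell$-good for any $k\ge 1$.}

By Shapiro's lemma, it follows that the relative pro-$\ell$ completion of $\Gamma_{g,n}$ does not
compute the cohomology of $\Gamma_{g,n}$ with coefficients in $\F_\ell[\Sp_{2g}(\F_\ell)]$. Since
$\Gamma_{g,n}[\ell^k]$ is $\ell$-open in $\Gamma_{g,n}[\ell]$, Theorem 1.1 is a special case of the
next statement.

{\bf Theorem 1.2.} {\it Let $g\ge 2$ and let $\ell\ge 7$ be a prime. There are $i\ge 1$ and
$c\in H^i(\Gamma_g[\ell];\F_\ell)$ with the following property. For every $n\ge 0$ and every
$\ell$-open subgroup $\Lambda$ of $\Gamma_{g,n}[\ell]$, the pull-back of $c$ to $\Lambda$ lies
outside the image of the comparison map of $\Lambda$. In particular, this pull-back is never zero.}

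{\bf Remark.} Some restriction on $\ell$ is necessary. The group $\Gamma_2[2]$ is a central
extension of the $2$-good group $\Gamma_{0,6}$ by $\Z/2$, so it is $2$-good. We do not settle the
cases $\ell=3,5$, nor the case $\ell=2$, $g\ge 3$. Our results do not decide whether $\Gamma_g$ is
good with respect to its full profinite completion.

We prove Theorem 1.2 by comparing two Galois actions. Let $k$ be the maximal pro-$\ell$ extension of
$\Q(\mu_\ell)$. For $\ell$ odd, let $X_n$ be the moduli space over $k$ of smooth $n$-pointed curves
of genus $g$ with a symplectic level $\ell$ structure. It is a smooth geometrically connected
variety, and $X_n(\C)$ is a classifying space for $\Gamma_{g,n}[\ell]$. In Section 2 we show that
all its $\ell$-covers are defined over $k$, in the following strong sense.

{\bf Theorem 1.3.} {\it Let $g\ge 2$ and let $\ell$ be odd. The natural map
$\Gamma_{g,n}[\ell]\to\Gamma_{g,n}[\ell]^{(\ell)}$ extends to a continuous homomorphism defined on
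the arithmetic fundamental group $\pi_1(X_n)$.}

Hence the classes that come from the completion are fixed by $\Gal(\Qb/k)$, and it remains to find a
class that is not. Let $\V$ be the $\ell$-adic local system on the moduli stack $\MM_g$ given by the
first cohomology of the curves. In Section 3 we prove the following.

{\bf Theorem 1.4.} {\it Let $g\ge 2$, and let $f$ be a cuspidal eigenform for ${\rm SL}_2(\Z)$. Then
the Galois representation $\rho_f$ is a constituent of $H^*_c(\MM_g;\V^{\otimes j})$ for infinitely
many $j$.}

This deals with the primes $\ell\ge 11$. For $\ell=7$ we apply the same argument to a Siegel cusp
form whose mod $7$ representation was determined by Dieulefait \cite{Dieu}. The proofs of Theorems
1.1 and 1.2 are completed in Section 4, and a lemma on graphs is postponed to Section 5.

Here is the closest earlier work. Hoshi and Iijima \cite{HI} disproved the pro-$\ell$ congruence
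subgroup property in genus one for $\ell\ge 11$, by showing that the Galois action on the pro-$\ell$
fundamental group of a modular curve is not pro-$\ell$. The idea of using this kind of obstruction is
theirs. Theorem 1.3 shows that in higher genus it is invisible on the pro-$\ell$ fundamental group,
and we look for it in cohomology instead. Totally degenerate curves are used to study the Galois
action in \cite{IN}, and in \cite{HM}, where the action is shown to be unramified outside $\ell$.

For the discriminant form $\Delta$, Canning, Larson, Payne and Willwacher \cite{CLPW1}, building on
\cite{PW}, found Tate twists of $\rho_\Delta$ in the cohomology of suitable spaces $\MM_{g,n}$ of
every positive genus. This could replace Theorem 1.4 when $\ell\ne 7,691$. They study the form of
weight $16$ in \cite{CLPW2}. These papers use vanishing theorems for the cohomology of $\Mb_{g,n}$
in low degree. We use the same sum over stable graphs, which goes back to Getzler and Kapranov
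\cite{GK}, but we need no such vanishing theorem.


\section{The Galois action on the pro-$\ell$ completion}

In this section $\ell$ is odd and $g\ge 2$. Put $\GG=\Gal(\Qb/k)$. The maximal pro-$\ell$ extension
of $k$ is a pro-$\ell$ Galois extension of $\Q(\mu_\ell)$, so it equals $k$. Thus
\begin{equation}\label{perfect}
\text{\it every continuous homomorphism from $\GG$ to a pro-$\ell$ group is trivial.}
\end{equation}
We consider continuous actions of $\GG$ on finite $\Z_\ell$-modules and on finite dimensional
$\ell$-adic vector spaces. Such a module is called {\it Eisenstein} if $\GG$ acts trivially.

{\bf Lemma 2.1.} {\it Subquotients, extensions, duals and tensor products of Eisenstein modules are
Eisenstein. An $\ell$-adic representation of $\Gal(\Qb/\Q)$ is Eisenstein if and only if its
semisimplified reduction is a sum of powers of the mod $\ell$ cyclotomic character.}

{\bf Proof.} On an extension of two trivial modules $\GG$ acts through a pro-$\ell$ group, hence
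trivially by (\ref{perfect}). The other closure properties are clear. A representation is Eisenstein
exactly when $\Gal(\Qb/\Q(\mu_\ell))$ has pro-$\ell$ image. This means that this normal subgroup
acts trivially on the semisimplified reduction. \qed

We call {\it positive multitwist} a product $\prod_e T_e^{n_e}$, where $e$ runs over the curves of
a pants decomposition of the marked surface, $T_e$ is the Dehn twist about $e$, and all $n_e\ge 1$.

{\bf Lemma 2.2.} {\it The group $\Gamma_{g,n}[\ell]$ is generated by the positive multitwists that
it contains.}

{\bf Proof.} We first allow arbitrary integers $n_e$. By Mennicke \cite{Men}, the level $\ell$
subgroup of $\Sp_{2g}(\Z)$ is generated by $\ell$-th powers of transvections. By Birman and Powell
\cite{Pow}, the Torelli group is generated by separating twists and bounding pair maps. This settles
the case $n=0$. Multitwists lift to multitwists when a marked point is added, and the kernel of
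$\Gamma_{g,n}[\ell]\to\Gamma_{g,n-1}[\ell]$ is generated by pushes along simple loops, which are
multitwists. The case $n>0$ follows by induction. Finally, let
$\tau=\prod_eT_e^{n_e}\in\Gamma_{g,n}[\ell]$ and $T=\prod_eT_e$. For $N$ large, $\tau T^{N\ell}$ and
$T^{N\ell}$ are positive multitwists in $\Gamma_{g,n}[\ell]$. \qed

The next lemma goes back to Burnside and P.~Hall. It is obtained by applying the proof of
\cite[Theorem 2.4]{Paris} to the finite quotients of $P$ by its lower $\ell$-central series.

{\bf Lemma 2.3.} {\it Let $P$ be a finitely generated pro-$\ell$ group. The automorphisms of $P$
that act trivially on $H_1(P;\F_\ell)$ form a pro-$\ell$ group.} \qed

{\bf Proof of Theorem 1.3.} Write $\Gamma=\Gamma_{g,n}$, $P=\Gamma[\ell]^{(\ell)}$,
$S=\Sp_{2g}(\F_\ell)$ and $\Pi=\pi_1(\MM_{g,n}\otimes k)$. By \cite{Oda}, $\Pi$ is an extension of
$\GG$ by the profinite completion $\widehat\Gamma$. Since $k$ contains $\mu_\ell$, the action on the
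mod $\ell$ cohomology of the curves is a homomorphism $\Pi\to S$, and its kernel is $\pi_1(X_n)$.
As $\widehat\Gamma$ maps onto $S$, we have $\Pi/\widehat{\Gamma[\ell]}=S\times\GG$. This group acts
by conjugation on
\[
A=H_1(\Gamma[\ell];\F_\ell)=H_1(P;\F_\ell)\,.
\]

{\bf Claim 1.} {\it Let $\tau\in\Gamma[\ell]$ be a positive multitwist. There are a
$\widehat\Gamma$-conjugate $\tau'$ of $\tau$ and a continuous section $s:\GG\to\pi_1(X_n)$ such that
$s(\gamma)\,\tau'\,s(\gamma)^{-1}=\tau'^{\,\chi(\gamma)}$ for all $\gamma\in\GG$, where $\chi$ is the
cyclotomic character.}

{\bf Proof of Claim 1.} Write $\tau=\prod_eT_e^{n_e}$. Glue copies of $\P^1_k$ at the points
$0,1,\infty$ according to the pants decomposition. This gives a stable $n$-pointed curve $C_0$ over
$k$. It has a deformation over $k[[t]]$ with local equation $xy=t^{n_e}$ at the node $e$. The generic
fibre $C$ is smooth, so it defines a homomorphism to $\Pi$ from the absolute Galois group
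$\widehat\Z(1)\rtimes\GG$ of $k((t))$. A generator of $\widehat\Z(1)$ is sent to a conjugate $\tau'$
of $\tau$, by the Picard--Lefschetz description of the monodromy. Let $s$ be the restriction to
$\GG$. The displayed relation holds already in $\widehat\Z(1)\rtimes\GG$.

It remains to see that $s(\GG)$ has trivial image in $S$. Specialization identifies the geometric
cohomology group $H^1(C_0;\F_\ell)$ with a Lagrangian subspace of $H^1(C;\F_\ell)$. This subspace is
the cohomology of the dual graph. The Galois group acts trivially on it, because all components,
nodes and branches of $C_0$ are defined over $k$. The quotient is a Tate twist of the dual of the
subspace, so the action on it is trivial too. By Lemma 2.1, $s(\GG)$ acts trivially on
$H^1(C;\F_\ell)$.

{\bf Claim 2.} {\it The factor $\GG$ of $S\times\GG$ acts trivially on $A$.}

{\bf Proof of Claim 2.} In Claim 1, the image of $s(\gamma)$ in $S\times\GG$ is $(1,\gamma)$, and
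$\chi(\gamma)\equiv 1$ mod $\ell$. So $\GG$ fixes the class of $\tau'$ in $A$. The class of $\tau$ is
a translate of this class under $S$, which commutes with $\GG$. Hence it is fixed as well, and these
classes span $A$ by Lemma 2.2.

Now take any one of the sections $s$ of Claim 1, so that
$\pi_1(X_n)=\widehat{\Gamma[\ell]}\rtimes s(\GG)$. The group $s(\GG)$ acts on $P$, and the induced
action on $A$ is trivial by Claim 2. By Lemma 2.3 and (\ref{perfect}), it acts trivially on $P$.
Therefore $\widehat{\Gamma[\ell]}\to P$ extends to the homomorphism $\pi_1(X_n)\to P$ that kills
$s(\GG)$. \qed


\section{Cusp forms in the cohomology of $\MM_g$}

In this section $\ell$ is any prime and $E=\Qb_\ell$. A representation means a continuous finite
dimensional $E$-representation of $\Gal(\Qb/\Q)$ that is unramified at almost all primes. The
cohomology of a stack over $\Q$ is always taken over $\Qb$.

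Let $R$ be the $E$-vector space with basis the irreducible representations. It is a ring under the
tensor product. We write $\langle x,\rho\rangle$ for the coefficient of $\rho$ in $x\in R$, and we
put $\L=E(-1)$. By Chebotarev's theorem, an element of $R$ is determined by its traces at the
geometric Frobenius elements $\Fr_p$, for almost all $p$. If $\sigma$ is a finite order automorphism
of a representation $H$, with eigenspaces $H_\zeta$, we call $\sum_\zeta\zeta\,[H_\zeta]\in R$ the
{\it $\sigma$-twisted class} of $H$. Its trace at $\Fr_p$ is the trace of $\sigma\Fr_p$ on $H$.

An irreducible representation is {\it effective} if it is a constituent of the compactly supported
cohomology of a variety over $\Q$. It is {\it divisible} if it has the form $\L\otimes\rho'$ with
$\rho'$ effective. The effective representations span a subring $R^+$ of $R$, and the divisible ones
span the ideal $\L R^+$. By resolution of singularities, every effective representation occurs in the
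cohomology of a smooth proper variety. So it is pure of weight $\ge 0$ \cite{WeilII}, and its
Hodge--Tate weights are $\ge 0$, with the convention that $\L$ has Hodge--Tate weight $1$. In
particular, a representation with $0$ among its Hodge--Tate weights is not divisible.

Let $J_j$ be the span of the effective representations that are divisible or have weight $\ge j$.
Then $J_0=R^+$ and $J_iJ_j\subset J_{i+j}$.

Let $\HH$ be the sheaf on $\Mb_{h,m}$ whose stalk at a stable curve $C$ is $H^1(C;E)$. Its
restriction to $\MM_{h,m}$ is $\V$. For $h\ge1$, let $R_{<h}$ be the subring of $R$ spanned by the
constituents of the tensor products of the groups $H^i_c(\MM_{h',m};\V^{\otimes j})$ with $h'<h$.

A stratum $Z$ of $\Mb_{h,m}$ is a finite quotient of a product $\prod_v\MM_{h_v,m_v}$. On this
product, $\HH$ is an extension of $\bigoplus_v\V_v$ by a constant sheaf. Moreover, $\V[-1]$ is a
direct summand of the derived direct image of the constant sheaf of the universal curve. The K\"unneth
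formula now gives the following fact, which we use repeatedly.

\begin{itemize}
\item[$(*)$] Let $\UU$ be a local system on $Z$ that becomes constant on the product. Then the
constituents of $H^*_c(Z;\HH^{\otimes j}\otimes\UU)$ are effective. If $h_v<h$ for all $v$, they lie
in $R_{<h}$.
\end{itemize}

With the convention $\MM_1=\MM_{1,1}$, we set
\[
e_{g,j}=\sum_i(-1)^i\,[H^i_c(\MM_g;\V^{\otimes j})]\in R\,.
\]

{\bf Proposition 3.1.} {\it Let $h\ge 1$, and let $\rho$ be an irreducible representation that is not
divisible and does not lie in $R_{<h}$. Suppose that $\langle e_{h,j},\rho\rangle\ne 0$ for some
$j\ge 2$. Then, for every $g>h$, we have $\langle e_{g,j},\rho\rangle\neq 0$ for infinitely many $j$.}

The proof rests on a count of graphs. Graphs may have loops and multiple edges, and their
automorphisms are taken to act on half-edges. For $r\ge 0$, define
\[
Q_r(z)=\sum_G\frac{(-1)^{|E(G)|}}{|\Aut\, G|}\,z^{m(G)}\,.
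\]
Here $G$ runs over the finitely many connected graphs with first Betti number $r$ that have one
distinguished vertex, of arbitrary valence $m(G)$, and whose other vertices have valence $\ge 3$.
The following lemma is proved in Section 5.

{\bf Lemma 3.2.} {\it For $r\ge 1$, the polynomial $Q_r(z)$ is divisible by $z$, and it vanishes to
order at most $2$ at $z=1$.}

{\bf Proof of Proposition 3.1.} For a stable curve $C$ over $\F_p$, let $a(C)$ be the trace of
Frobenius on $H^1(C_{\overline\F_p};E)$. All sums over points of stacks are weighted by the inverse
orders of the automorphism groups, and we use the trace formula of \cite{Beh}.

For a stable type $(b,m)$ and a permutation $\sigma$ of the $m$ markings, let
$\Phi_{b,m,\sigma,j}\in R^+$ be the alternating sum of the $\sigma$-twisted classes of the groups
$H^i(\Mb_{b,m};\HH^{\otimes j})$. Its trace at $\Fr_p$ is the sum of $a(C)^j$ over the $\F_p$-points
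of the form of $\Mb_{b,m}$ twisted by $\sigma$. We form the series
\[
\Phi_{b,m,\sigma}(u)=\sum_{j\ge0}\Phi_{b,m,\sigma,j}\,\frac{u^j}{j!}\,,\qquad
F_g(u)=\sum_{j\ge0}e_{g,j}\,\frac{u^j}{j!}\,,
\]
and we drop $\sigma$ from the notation when $\sigma=1$. By $(*)$, the coefficients of
$\Phi_{b,m,\sigma}$ lie in $R_{<h}$ if $b<h$.

{\bf Step 1.} {\it We show that $\Phi_{b,m,\sigma,j}\in J_j$.}

Let $\iota:\MM_{b,m}\to\Mb_{b,m}$ be the inclusion. Its complement is a normal crossing divisor,
whose branches at a curve $C$ correspond to the nodes of $C$. The inertia group at $C$ acts on $\V$
unipotently, through the group $I=\Z_\ell(1)^{\{\text{nodes}\}}$. The stalk of
$R\iota_*\V^{\otimes j}$ at $C$ is the cohomology of $I$ with coefficients in $\V^{\otimes j}$.

The nearby fibre of $\V$ is an extension of $H_1(G_C;E)(-1)$ by $H^1(C;E)$, where $G_C$ is the dual
graph, and $I$ acts trivially on both pieces. Also $H^q(I;E)=\Lambda^q(E^{\{\text{nodes}\}})(-q)$.
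So, at an $\F_p$-point $C$ of the twisted form, the trace of Frobenius on $R\iota_*\V^{\otimes j}$ is
\[
\big(a(C)+p\,a_0(C)\big)^j\,\det\big(1-p\,\Fr_p\mid E^{\{\text{nodes}\}}\big)\,,
\]
where $a_0(C)$ is the trace on $H_1(G_C;E)$. On each stratum, this differs from $a(C)^j$ by a sum of
terms $\pm p^q a(C)^i\,{\rm tr}(\Fr_p\mid\UU_C)$ with $q\ge 1$ and $\UU$ as in $(*)$.

Summing over $C$, we find that $\Phi_{b,m,\sigma,j}$ is congruent modulo $\L R^+$ to the alternating
sum of the twisted classes of the ordinary cohomology groups $H^i(\MM_{b,m};\V^{\otimes j})$. Since
$\MM_{b,m}$ is smooth and $\V$ is pure of weight $1$, these groups have weights $\ge i+j\ge j$
\cite{WeilII}.

{\bf Step 2.} {\it We show that, modulo $\L R^+$,}
\[
\Phi_{0,m}(u)\equiv 1\,,\qquad \Phi_{b,m+1}(u)\equiv(1-\partial_u)\,\Phi_{b,m}(u)\,.
\]

In genus zero we have $\HH=0$, and the cohomology of $\Mb_{0,m}$ in positive degrees is a sum of
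positive powers of $\L$. For the second congruence, recall that $\Mb_{b,m+1}$ is the universal curve
over $\Mb_{b,m}$, and that forgetting a point does not change $a(C)$. The fibre over $C$ has
$1-a(C)+p\,\kappa(C)$ rational points, where $\kappa(C)$ is the trace of Frobenius on the set of
geometric components. The last term contributes an element of $\L R^+$, by $(*)$.

{\bf Step 3.} {\it We express $F_g$ as a sum over stable graphs.}

For a stable curve $C$ of genus $g$ over $\F_p$, consider the sum of $(-1)^{o(T)}$ over the
Frobenius-stable sets $T$ of nodes, where $o(T)$ is the number of Frobenius orbits in $T$. This sum
is $1$ if $C$ is smooth, and $0$ otherwise.

The pairs $(C,T)$ are the $\F_p$-points of the disjoint union of the stacks
$[(\prod_v\Mb_{h_v,m_v})/\Aut\,G]$. Here $G$ runs over the stable graphs of genus $g$ without legs,
and $h_v$ and $m_v$ are the genus and the valence of the vertex $v$. A sum over the points of such a
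quotient is the average, over $\sigma\in\Aut\,G$, of the sums over the points of the
$\sigma$-twisted forms of the product. On the twisted form we have
\[
a(C)=t(G,\sigma)+\sum_{\sigma v=v}a(C_v)\,,\qquad
t(G,\sigma)={\rm tr}\big(\sigma\mid H^1(G;\Q)\big)\in\Z\,.
\]
Therefore
\begin{equation}\label{graphsum}
F_g(u)=\sum_G\frac1{|\Aut\,G|}\sum_{\sigma\in\Aut\,G}(-1)^{o(G,\sigma)}\,e^{t(G,\sigma)u}\,
N(G,\sigma)\prod_{\sigma v=v}\Phi_{h_v,m_v,\sigma_v}(u)\,.
\end{equation}
In this formula $o(G,\sigma)$ is the number of orbits of $\sigma$ on the edges, and $\sigma_v$ is the
induced permutation of the half-edges at $v$. The factor $N(G,\sigma)\in R^+$ is the alternating sum
of the twisted classes of the cohomology groups of $\prod_{\sigma v\ne v}\Mb_{h_v,m_v}$.

By Step 1, the coefficient of $u^j$ in $N(G,\sigma)\prod_v\Phi_{h_v,m_v,\sigma_v}(u)$ lies in $J_j$.
The representation $\rho$ is effective, because it occurs in some $e_{h,j}$, and it is not divisible.
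So $\langle J_j,\rho\rangle=0$ as soon as $j$ exceeds the weight of $\rho$.

{\bf Conclusion of Step 3.} We have a finite sum
\[
\langle F_g(u),\rho\rangle=\sum_{t\in\Z}e^{tu}P_t(u)\,,
\]
where $P_t$ is a {\it polynomial}, which collects the pairs $(G,\sigma)$ with $t(G,\sigma)=t$.

{\bf Step 4.} {\it We put $r=g-h\ge 1$ and show that $P_r\ne 0$.}

If all the vertices of $G$ have genus $<h$, then the term of $(G,\sigma)$ in (\ref{graphsum}) has
coefficients in $R_{<h}$, and it does not contribute. Otherwise $t(G,\sigma)\le b_1(G)\le r$.

Suppose that $t(G,\sigma)=r$. Then $b_1(G)=r$, one vertex $v_0$ has genus $h$, all the others have
genus $0$, and $\sigma$ acts trivially on $H^1(G;\Q)$. So $\sigma$ fixes $v_0$ and induces a finite
order automorphism of the free group $\pi_1(G,v_0)$ that is trivial on homology. Such an automorphism
is the identity \cite{BT}. Hence $\sigma$ fixes every reduced loop based at $v_0$. These loops cover
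$G$, since the vertices other than $v_0$ have valence $\ge 3$. It follows that $\sigma=1$.

Thus the graphs that contribute to $P_r$ are those in the definition of $Q_r$, with $\sigma=1$. Put
$m_0=1$ if $h=1$, and $m_0=0$ if $h\ge 2$. Let $P(u)=\langle\Phi_{h,m_0}(u),\rho\rangle$, which is a
polynomial by Step 1. By Step 2,
\[
P_r(u)=q(1-\partial_u)\,P(u)\,,\qquad\text{where } q(z)=Q_r(z)/z^{m_0}\,.
\]
The boundary strata of $\Mb_{h,m_0}$ only involve curves of genus $<h$. So $(*)$ gives
$P(u)=\langle F_h(u),\rho\rangle$, and our hypothesis says that $\deg P\ge 2$. By Lemma 3.2,
$q(1-\partial_u)$ is the product of $\partial_u^\nu$, for some $\nu\le 2$, with an operator that is
invertible on polynomials. Hence $P_r\ne0$.

The series $e^{tu}$ are linearly independent over $E[u]$, and $r\ne 0$. So
$\langle F_g(u),\rho\rangle$ is not a polynomial, which is the assertion. \qed

{\bf Proof of Theorem 1.4.} Let $w\ge 12$ be the weight of $f$. By the Eichler--Shimura theory
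\cite{Del}, the Euler characteristic of $H^*_c(\MM_{1,1};\Sym^{w-2}\V)$ is $-1-\sum_{f'}\rho_{f'}$,
where $f'$ runs over the normalized cuspidal eigenforms of weight $w$. The representation $\rho_f$ is
irreducible of dimension $2$, with Hodge--Tate weights $0$ and $w-1$. So it is not divisible, and it
does not lie in $R_{<1}=E[\L]$. The local system $\V^{\otimes(w-2)}$ is the sum of $\Sym^{w-2}\V$ and
of smaller symmetric powers tensored with positive powers of $\L$. Hence
$\langle e_{1,w-2},\rho_f\rangle\neq0$, and Proposition 3.1 applies with $h=1$. \qed


\section{Failure of $\ell$-goodness}

We return to the notation of Section 2. We first find a class that is moved by $\GG$, and then we
show that it survives in all the relevant covers.

{\bf Lemma 4.1.} {\it Let $\ell\ge 7$ and $g\ge 2$. For some $j$, the representation
$H^*_c(\MM_g;\V^{\otimes j})$ is not Eisenstein.}

{\bf Proof.} {\bf Case 1.} $\ell\ge 11$.

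Swinnerton-Dyer \cite{SD} determined the primes at which the reduction of $\rho_f$ is reducible, for
the first few forms $f$. They are $2,3,5,7,691$ for the form of weight $12$, and $2,3,5,7,11,3617$
for the form of weight $16$. By Lemma 2.1, one of these two representations is not Eisenstein. We
conclude by Theorem 1.4.

{\bf Case 2.} $\ell=7$.

By Serre \cite{Serre}, the semisimplified mod $7$ reduction of $\rho_f$ is a sum of powers of the
cyclotomic character, for every cuspidal eigenform $f$ of level one. The constituents of
$H^*_c(\MM_{1,m};\V^{\otimes j})$ are Tate twists of such $\rho_f$ and of the trivial representation.
So all the irreducible representations in $R_{<2}$ are Eisenstein.

Dieulefait \cite{Dieu} proved that there is a Siegel cuspidal eigenform of genus $2$, level one and
weight $28$ whose four-dimensional $7$-adic representation $\rho$ has projective residual image
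${\rm PGSp}_4(\F_7)$. This $\rho$ is irreducible and not Eisenstein, so it does not lie in $R_{<2}$.
Its Hodge--Tate weights are $0,26,27,53$ (see \cite{Weis}), so it is not divisible.

Let $\AA_2$ be the moduli stack of principally polarized abelian surfaces, and let $\V_{a,b}$ be the
local system of highest weight $(a,b)$, with $a+b$ even. By Petersen's theorem \cite{Pet}, the Euler
characteristic of $H^*_c(\AA_2;\V_{a,b})$ is congruent modulo $R_{<2}$ to minus the sum of the
representations attached to the cuspidal eigenforms of weight $\Sym^{a-b}\otimes\det^{b+3}$. In
particular, $\rho$ occurs for $(a,b)=(25,25)$, and no Tate twist of any of these Euler
characteristics contains $\rho$ with a positive coefficient.

Now $\V^{\otimes 50}$ is a sum of Tate twists of the $\V_{a,b}$, and $\V_{25,25}$ is one of the
summands. The complement of $\MM_2$ in $\AA_2$ is the locus of products of elliptic curves, whose
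contribution lies in $R_{<2}$. Hence $\langle e_{2,50},\rho\rangle\ne0$. This proves the lemma for
$g=2$. For $g>2$ we apply Proposition 3.1 with $h=2$. \qed

For a variety $X$ over $k$, we write $\bar X=X\otimes_k\Qb$. A lisse sheaf on $X$ is called {\it
unipotent} if it is an iterated extension of the constant sheaf $\F_\ell$. Recall that $X_0$ is the
moduli space of unpointed curves of genus $g$ with level $\ell$ structure.

{\bf Lemma 4.2.} {\it Let $\ell\ge 7$ and $g\ge 2$. Then $H^*(\bar X_0;\F_\ell)$ is not Eisenstein.}

{\bf Proof.} Suppose that it is. Let $\V_{\Z_\ell}$ be the natural lattice in $\V$. The level
structure makes $\V_{\Z_\ell}/\ell$ constant on $X_0$, so the sheaves
$\V_{\Z_\ell}^{\otimes j}/\ell^q$ are unipotent. By Lemma 2.1, their cohomology on $\bar X_0$ is
Eisenstein. Passing to the limit, $H^*(\bar X_0;\V^{\otimes j})$ is Eisenstein. It contains
$H^*(\MM_g;\V^{\otimes j})$, because $X_0\to\MM_g\otimes k$ is a finite \'etale cover. By Poincar\'e
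duality, $H^*_c(\MM_g;\V^{\otimes j})$ is Eisenstein for all $j$. This contradicts Lemma 4.1. \qed

{\bf Lemma 4.3.} {\it Let $\varphi:Y\to X$ be a surjective morphism of varieties over $k$ such that
all the sheaves $R^q\varphi_*\F_\ell$ are unipotent. Suppose that $H^d(\bar X;\F_\ell)$ is Eisenstein
for all $d<i$. Then the same holds for $Y$. Moreover, if $c\in H^i(\bar X;\F_\ell)$ is not fixed by
$\GG$, then neither is $\varphi^*c$.}

{\bf Proof.} By Lemma 2.1, $H^d(\bar X;\UU)$ is Eisenstein for every unipotent $\UU$ and every $d<i$.
The first assertion follows from the Leray spectral sequence. The same spectral sequence shows that
the kernel $N$ of $\varphi^*$ in degree $i$ is an iterated extension of subquotients of
\[
H^{i-1}\big(\bar X;\varphi_*\F_\ell/\F_\ell\big)\quad\text{and}\quad
H^{i-1-q}\big(\bar X;R^q\varphi_*\F_\ell\big)\,,\ q\ge 1\,.
\]
So $N$ is Eisenstein. If $\varphi^*c$ were fixed, then $N+\F_\ell\,c$ would be an extension of
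Eisenstein modules, and $c$ would be fixed. \qed

{\bf Proof of Theorem 1.2.} By Lemma 4.2, there is a least $i$ such that
$H^i(\bar X_0;\F_\ell)=H^i(\Gamma_g[\ell];\F_\ell)$ is not Eisenstein. Clearly $i\ge1$. Choose a class
$c$ in this group that is not fixed by $\GG$.

Let $\Lambda$ be an $\ell$-open subgroup of $\Gamma_{g,n}[\ell]$, and let $U=\Lambda^{(\ell)}$ be the
corresponding open subgroup of $P=\Gamma_{g,n}[\ell]^{(\ell)}$. Let $\psi:\pi_1(X_n)\to P$ be the
homomorphism of Theorem 1.3. The subgroup $\psi^{-1}(U)$ defines a finite \'etale cover $Y\to X_n$
over $k$. It is geometrically connected, and $Y(\C)$ is a classifying space for $\Lambda$.

Each morphism in the tower
\[
Y\longrightarrow X_n\longrightarrow X_{n-1}\longrightarrow\cdots\longrightarrow X_0
\]
satisfies the hypothesis of Lemma 4.3. For the first one, the direct image of $\F_\ell$ is a
representation of the pro-$\ell$ group $P$, so it is unipotent. Each of the others is the complement
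of disjoint sections in a smooth proper curve with level $\ell$ structure. Its direct images are
extensions of Tate twists of constant sheaves, and these twists are trivial over $k$. Consequently,
the pull-back of $c$ to $H^i(\bar Y;\F_\ell)=H^i(\Lambda;\F_\ell)$ is not fixed by $\GG$.

On the other hand, $\psi$ restricts to a homomorphism $\pi_1(Y)\to U$ that extends $\Lambda\to U$. So
the comparison map of $\Lambda$ factors as
\[
H^i(U;\F_\ell)\longrightarrow H^i(Y;\F_\ell)\longrightarrow H^i(\bar Y;\F_\ell)\,,
\]
where the middle term is the \'etale cohomology of $Y$ over $k$. Its image is therefore fixed by
$\GG$, and it does not contain the pull-back of $c$. \qed


\section{A lemma on graphs}

It remains to prove the statement used in Section 3. The evaluation of sums of this kind by a formal
Gaussian integral is a standard technique (see \cite{GK}, \cite{PW}).

{\bf Lemma 3.2.} {\it For $r\ge 1$, the polynomial $Q_r(z)$ is divisible by $z$, and it vanishes to
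order at most $2$ at $z=1$.}

We first compute the generating series.

{\bf Lemma 5.1.} {\it For every integer $z\ge 1$ we have
$\displaystyle\sum_{r\ge0}Q_r(z)\,\hbar^r=\prod_{i=0}^{z-1}(1-i\hbar)$.}

{\bf Proof.} Let $\langle\,\cdot\,\rangle$ be the formal Gaussian average in a variable $x$ with
variance $-\hbar$. Thus $\langle x^{2q}\rangle=(2q-1)!!\,(-\hbar)^q$, the odd moments vanish, and
$\langle xf\rangle=-\hbar\langle f'\rangle$. Put
\[
W(x)=\hbar^{-1}\sum_{m\ge 3}\frac{x^m}{m!}\,,\qquad Z(z)=\big\langle e^{zx+W(x)}\big\rangle\,.
\]
By Wick's formula, $Z(z)$ is a sum over the graphs, connected or not, with one distinguished vertex
and with all other vertices of valence $\ge3$. The weight of a graph is
$(-\hbar)^{|E(G)|}\,\hbar^{-v(G)}\,z^{m(G)}/|\Aut\,G|$, where $v(G)$ is the number of
undistinguished vertices. Only finitely many graphs contribute to each power of $\hbar$.

Division by $Z(0)$ removes the components that miss the distinguished vertex. For a connected graph we
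have $|E(G)|-v(G)=b_1(G)$. Hence $Z(z)/Z(0)=\sum_rQ_r(z)\hbar^r$.

Now take $f=e^{zx+W(x)}$. Since $\hbar W'(x)=e^x-1-x$, we get
\[
\langle xf\rangle=-\hbar\langle f'\rangle=-\hbar z\,Z(z)-Z(z+1)+Z(z)+\langle xf\rangle\,.
\]
So $Z(z+1)=(1-z\hbar)Z(z)$, and the formula follows. \qed

{\bf Proof of Lemma 3.2.} For $r\ge 1$, every graph in the definition of $Q_r$ has $m(G)\ge 1$. So
$z$ divides $Q_r(z)$.

Let $B_q(z)$ be the Bernoulli polynomials, and let $S_q(z)=(B_{q+1}(z)-B_{q+1}(0))/(q+1)$. For
$q\ge1$ and an integer $z\ge 1$ we have $S_q(z)=\sum_{i=0}^{z-1}i^q$. Lemma 5.1 gives
\[
\sum_{r\ge0}Q_r(z)\,\hbar^r=\exp\Big(-\sum_{q\ge1}\frac{S_q(z)}{q}\,\hbar^q\Big)
\]
for all such $z$, and therefore identically in $z$. Put $b_q=B_q(1)$. Then $b_1=1/2$, $b_q=0$ for odd
$q\ge3$, and $b_q\ne0$ for even $q$. For $q\ge1$ we have
\[
S_q(1+y)=b_q\,y+\tfrac q2\,b_{q-1}\,y^2+O(y^3)\,.
\]
It follows that, for $r\ge1$,
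\[
Q_r(1+y)=-\frac{b_r}{r}\,y+\frac12\Big(-b_{r-1}+\sum_{q=1}^{r-1}\frac{b_q\,b_{r-q}}{q(r-q)}\Big)y^2
+O(y^3)\,.
\]
If $r=1$ or $r$ is even, the coefficient of $y$ is not zero. If $r\ge3$ is odd, only the terms $q=1$
and $q=r-1$ of the inner sum survive. The coefficient of $y^2$ is then
\[
-\frac{(r-2)\,b_{r-1}}{2(r-1)}\,,
\]
which is not zero. \qed


\end{document}
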